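# Hawking's rigidity theorem for extremal black holes without analyticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth rotating degenerate horizon of a stationary vacuum black hole is a Killing horizon, and that the spacetime is axisymmetric near it. In four dimensions this holds for spherical horizons and every cosmological constant, except at the triple-root point when Λ > 0. No analyticity or smallness is assumed. If no null geodesic orthogonal to the stationary field is trapped, the symmetry extends to the whole exterior. Under that condition we obtain uniqueness of extremal Kerr among smooth black holes.

## 1. Introduction

### Previous results

Hawking's rigidity theorem [Ha] says that the horizon of a stationary vacuum black hole is a Killing horizon, so that a rotating black hole is axisymmetric. Its proof assumes that the metric is analytic. So do the versions that allow degenerate horizons, by Moncrief–Isenberg [MI] and Hollands–Ishibashi [HI].

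For **nondegenerate** horizons, analyticity has been removed.

- Friedrich–Rácz–Wald [FRW] constructed the Killing field inside the black hole. Alexakis–Ionescu–Klainerman [AIK] constructed it on both sides of a bifurcate horizon. Petersen [Pe] dispensed with the bifurcation surface.
- Radu [R1] proved uniqueness of subextremal Kerr under a nontrapping condition, as conjectured in [IK].
- Building on [R2], Huang–Li–Li–Zhu [HLLZ] removed the nontrapping condition, given a maximal slice. These global theorems require Λ = 0 and a bifurcation sphere.

For smooth **degenerate** horizons, Rácz [Rá] raised the question whether the horizon Killing field exists. Dunajski–Lucietti [DL] and Colling [Co] obtain symmetries of the near-horizon limit, but not of the spacetime. Zhou [Zh] proves unique continuation for metrics already assumed to have a degenerate Killing horizon. Smooth uniqueness of rotating degenerate black holes is listed as open in [HLLZ, §1.3].

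### New results

Let (M,g) be a connected, time-oriented Lorentzian manifold of dimension at least four, smooth up to its boundary H, with Ric = Λg. One should think of an exterior region together with its future horizon. We assume throughout:

- **(H1)** T is a Killing field tangent to H, whose flow is complete, free and proper.
- **(H2)** H is null and non-expanding. It has a compact, connected, orientable section S that meets each null generator exactly once, transversally.
- **(H3)** H is *degenerate*: its generators are complete geodesics.

For a Killing horizon, (H3) means zero surface gravity. We do not assume that H is a Killing horizon.

By Raychaudhuri's equation H is shear-free, so the space of generators S carries a Riemannian metric γ₀. The field T induces a Killing field Y of γ₀. If Y = 0, then H is already a Killing horizon of T. We therefore assume that H is *rotating*, meaning Y ≢ 0.

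When the flow of Y is periodic, as it always is on S², H has a near-horizon geometry (see §2)

$$g_0=\Gamma\,(A\rho^2dv^2+2\,dv\,d\rho)+(\gamma_0)_{ab}(dx^a+\rho k^adv)(dx^b+\rho k^bdv).\tag{1}$$

Here Γ is a positive function on S, k is a Killing field of γ₀, and A is a constant.

**Theorem 1.** *Let dim M = 4 and S ≅ S². If Λ > 0, assume A ≠ 0. Then a T-invariant neighbourhood of H carries a Killing field K that commutes with T and is nonzero and tangent to the generators on H. The Killing field Z = T − K generates a nontrivial circle action.*

The excluded case is the near-horizon geometry of Kerr–de Sitter with three coincident horizons. Theorem 1 is a consequence of the following statement.

**Theorem 2.** *The same conclusion holds in any dimension if Y is periodic and one of the following holds:*

1. *A > 0;*
2. *A < 0, and at each point of S there is c ∈ ℝ with $|k-cY|^2_{\gamma_0}<-A\Gamma$.*

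If the stationary spacetime continues across H, the proof applies on both sides.

For the global result put Q = (M∖H)/T. We use the nontrapping condition of [IK, R1]:

- **(NT)** No inextendible null geodesic of M∖H orthogonal to T projects into a compact subset of Q.

**Theorem 3.** *Let dim M = 4, S ≅ S² and A < 0 (which is automatic if Λ ≤ 0). Assume that {g(T,T) ≥ 0}/T is compact in M/T and that (NT) holds. Then g is real-analytic on M∖H. If M is simply connected, K extends to a Killing field on M.*

**Corollary 4.** *Consider a smooth, four-dimensional, asymptotically flat, stationary vacuum spacetime that is I⁺-regular in the sense of [CC]. If its horizon is connected, rotating and degenerate, and (NT) holds, then its domain of outer communications is isometric to that of extremal Kerr.*

Theorems 1 and 2 need no assumption on the geometry away from H. We do not remove (NT) from the global statements.

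### Method

We use the scheme by which Chruściel and Delay [CD], following Biquard [Bi], extend Killing fields from the conformal infinity of a stationary spacetime:

1. Extend the candidate field in a geodesic gauge, and show that it is Killing to infinite order.
2. Derive a second-order system coupled to transport equations.
3. Use stationarity to remove the time derivative, and apply a Carleman estimate on the infinite end.

A degenerate horizon is also an infinite end, with coordinate s = −log ρ. But T is spacelike on a rotating horizon away from the zeros of Y, so the ellipticity used in [CD] is lost.

Rotation supplies a substitute. It makes the metric periodic along the generators, so the failure of K to be Killing has zero mean along them. Its frequency in a unit frame therefore grows like eˢ, and this makes a Carleman estimate possible.

The frame formulation in §3 follows [AIK]. The role of nonzero frequency is suggested by Rellich-type theorems [Hö, §17.2] and by work of Alexakis–Schlue at null infinity [AS].

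## 2. The symmetry to infinite order

Let p be the least period of Y. The time-p map of T preserves each generator. It acts there as an affine map of ℝ without fixed points, hence as a translation. So there is a unique smooth field K on H, tangent to the generators, with ∇_K K = 0 and with the same time-p map as T.

By uniqueness K commutes with T, so T − K generates a circle action on H. Choose v with Kv = 1, and average v over this action. Identifying S with {v = 0}, we get H = ℝ × S, K = ∂ᵥ and T = ∂ᵥ + Y.

Let L be the null field along H that is orthogonal to the level sets of v and has g(L,K) = 1. Replacing T by −T if necessary, we may assume that L points into M. The geodesics exp(rL) define Gaussian null coordinates on a collar ℝ × [0,r₀) × S. The width is uniform because H/T is compact. In these coordinates

$$g=2\,dv\,dr+r^2\alpha\,dv^2+2r\,h_a\,dx^a dv+\gamma_{ab}\,dx^adx^b,\qquad T=\partial_v+Y .$$

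The factor r² expresses ∇_K K = 0. All coefficients are p-periodic in v. We extend K as ∂ᵥ and must show that π = ∂ᵥg vanishes.

The next lemma is the argument of [MI]. We include the proof.

**Lemma 5.** *π = O(r^∞).*

*Proof.* We have $\pi_{r\mu}=0$. We prove by induction that

$$\pi_{ab}=O(r^m),\qquad \pi_{va},\ \pi_{vv}=O(r^{m+1}).\tag{2}$$

On H we have ∂ᵥγ = 0 and $0=\mathrm{Ric}_{va}=-\frac12\partial_vh_a$. This gives (2) for m = 1.

Recall that

$$\mathrm{Ric}_{\mu\nu}=\tfrac12g^{\kappa\lambda}\big(\partial_\kappa\partial_\mu g_{\lambda\nu}+\partial_\kappa\partial_\nu g_{\lambda\mu}-\partial_\kappa\partial_\lambda g_{\mu\nu}-\partial_\mu\partial_\nu g_{\kappa\lambda}\big)+g^{-1}*g^{-1}*\partial g*\partial g,$$

and that $g^{vr}=1$, $g^{vv}=g^{va}=0$, $g^{ra}=O(r)$, $g^{rr}=O(r^2)$.

Assume (2). Differentiate $\mathrm{Ric}_{ab}=\Lambda\gamma_{ab}$ in v and work modulo O(rᵐ). The second-order part gives $-\partial_v\partial_r\pi_{ab}$. In the quadratic part, only terms containing $\partial_r\pi_{cd}$ can contribute.

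The coefficients of those terms vanish on H. Indeed, on H the index r must be contracted with an index v on the other factor ∂g. The only nonzero such factor is $\partial_rg_{vc}$. Its own index r would need a second index v, and there is none.

Thus $\partial_v\partial_r\pi_{ab}=O(r^m)$. The coefficient of rᵐ in γ is therefore affine in v. Being periodic, it is independent of v. Hence π = O(r^{m+1}).

Now differentiate $\mathrm{Ric}_{r\mu}=\Lambda g_{r\mu}$ in v, for μ = v and μ = a. Modulo O(rᵐ), the only surviving term is $\frac12\partial_r^2\pi_{v\mu}$. So $\pi_{v\mu}=O(r^{m+2})$, which completes the induction. ∎

By Lemma 5, the pullbacks of g under (v,r) ↦ (v/ε, εr) converge smoothly to an Einstein metric g₀. It is obtained by replacing α, h, γ with their values α₀, h₀, γ₀ on H.

We use the following result on such metrics ([DL, §2]; for Λ > 0 in higher dimensions see the note added there, and [Co]).

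> There is a function Γ > 0, unique up to scale, such that k♭ = Γh₀ + dΓ is divergence-free. The field k is Killing (possibly zero), kΓ = 0, and
> $$A:=\Gamma\alpha_0-|k|^2/\Gamma=\tfrac12\Delta\Gamma+\Lambda\Gamma-|k|^2/(2\Gamma)\tag{3}$$
> is constant.

The substitution r = Γρ gives (1). Since Y preserves γ₀ and h₀, uniqueness of Γ gives YΓ = 0 and [Y,k] = 0.

*Theorem 2 implies Theorem 1.* The connected isometry group of a metric on S² embeds in SO(3). So Y is periodic, and k = cY for a constant c. It remains to check that A < 0 when Λ ≤ 0.

Integrating (3) gives A ≤ 0. Equality forces Λ = 0, k = 0 and Γ constant. Then g₀ is a product and γ₀ is flat, which is impossible on S². ∎

## 3. A wave–transport system with bounded coefficients

Consider frames $b_\mu$ and $e_\mu=e_\mu^\nu b_\nu$ on an Einstein manifold such that:

- the products $\eta_{\mu\nu}=g(e_\mu,e_\nu)$ are constant;
- $e_1=b_1$, and $\nabla_{e_1}e_\mu$ is a constant multiple of $e_\mu$;
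- $[b_1,b_\mu]$ is a constant multiple of $b_\mu$.

Write $e=(e_\mu^\nu)$. Let ω and R be the arrays of connection and curvature components in the frame $e_\mu$.

Apply the torsion identity to $[e_1,e_\mu]$, and the definition of curvature to the pair $(e_1,e_\mu)$. Together with the equation □Riem = Riem ∗ Riem + 2Λ Riem, this gives

$$b_1e=\mathcal P(e,\omega),\qquad b_1\omega=\mathcal P(\omega,R),\qquad \Box R=\mathcal P(e,\omega,b\omega,R,bR).$$

Each 𝒫 is a polynomial with constant coefficients, and $\Box=\eta^{\mu\nu}(e_\mu e_\nu-\omega_{\mu\nu}^\lambda e_\lambda)$ is the scalar wave operator.

Let δ be a derivation commuting with all $b_\mu$. Apply δ to these equations and to the b-derivatives of the first two. Then u = δR and y = δ(e, ω, be, bω) satisfy

$$|\Box u|+|b_1y|\le C(|u|+|bu|+|y|).\tag{4}$$

The constant C depends only on bounds for e, ω, R and their b-derivatives of order at most two.

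**Frames near H.** Take a local γ₀-orthonormal frame $X_a$ on S and set

$$b_0=r^{-1}\partial_v,\qquad b_1=r\partial_r,\qquad b_a=X_a,\qquad\delta=\partial_v .$$

Let ℬ be the algebra of p-periodic functions f that are smooth up to r = 0 and satisfy ∂ᵥf = O(r^∞). It is preserved by every $b_\mu$. It is also preserved by division by r, when the quotient is smooth. By Lemma 5 it contains the metric coefficients.

Parallel transport (K, L, X_a) from H along ∂ᵣ, obtaining $(\tilde K,\partial_r,\tilde X_a)$. The transport equation has coefficients in ℬ and constant initial data, so the components of these fields lie in ℬ. Put

$$e_0=r^{-1}\tilde K,\qquad e_1=r\partial_r,\qquad e_a=\tilde X_a .$$

Since dv = g(∂ᵣ,·), we have $dv(\tilde K)=1$ and $dv(\tilde X_a)=0$. The S-components of $\tilde K$ and the r-component of $\tilde X_a$ are O(r). Because $\tilde K$ is null, its r-component is O(r²).

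Hence the matrix e has entries in ℬ. It is invertible at r = 0, so its inverse also has entries in ℬ. By Koszul's formula, ω and R lie in ℬ.

Thus (4) holds **uniformly as r → 0**, and u and y vanish to infinite order on H. Moreover u = ∂ᵥR has zero mean in v.

The flow of T preserves e₀ and e₁, and rotates the $e_a$ by a matrix independent of v and r. So TR = m(x)R for a smooth matrix m. Differentiating in v gives |Tu| ≤ C|u|.

**Patching over S.** Changing the frame $X_a$ transforms u and y linearly, with coefficients depending only on x. Take a finite partition of unity χⱼ on S subordinate to such frames. From now on let u and y denote the collections $(\chi_ju^{(j)})_j$ and $(\chi_jy^{(j)})_j$.

At each point some χⱼ is bounded below. So, with s = −log ρ and ∂ₛ = −b₁, we have on [s₀,∞) × (ℝ/pℤ) × S

$$|\Box u|+|\partial_sy|\le C(|u|+|Du|+|y|),\qquad |Tu|\le C|u|,\qquad\int_0^pu\,dv=0.\tag{5}$$

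Here |Du| is any norm uniformly equivalent to $|\partial_su|+|e^s\partial_vu|+|d_Su|$.

**Proof of Theorem 2 when A > 0.** In this case Γg⁻¹(ds,ds) = −A + O(ρ), so the compact slices s = const are uniformly spacelike for large s. The coefficients of g in the frame $b_\mu$ are bounded, as are their b-derivatives and the brackets of the frame.

The usual energy estimate therefore applies to (5). For $E(s)=\int(|Du|^2+|u|^2+|y|^2)\,dv\,d\mathrm{vol}_{\gamma_0}$ it gives

$$E(s)\le Ce^{C(s'-s)}E(s')\qquad(s'>s).$$

The right side tends to zero as s′ → ∞. So y = 0, which gives ∂ᵥe = 0 and hence ∂ᵥg = 0. ∎

## 4. The Carleman estimate

Now let A < 0. Rescale Γ so that A = −1, and put $\hat\gamma=\gamma_0/\Gamma$. The field k is Killing for $\hat\gamma$. By condition 2 of Theorem 2 and compactness of S, there is θ < 1 such that

$$|kw|\le\theta\,|d_Sw|_{\hat\gamma}+C|Yw|\tag{6}$$

for every function w.

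In the coordinates (s,v,x) define

$$E_0=e^s\partial_v-k,\qquad E_1=\partial_s-E_0,\qquad |Dw|^2=(E_0w)^2+(E_1w)^2+|d_Sw|^2_{\hat\gamma}.$$

Then $[E_1,E_0]=E_0+k$. Integrals and divergences refer to the measure $ds\,dv\,d\mathrm{vol}_{\hat\gamma}$, for which E₀ and E₁ are divergence-free.

By (1) and Lemma 5,

$$G:=\Gamma g^{-1}=E_1\otimes E_1-E_0\otimes E_0+\hat\gamma^{-1}+O(e^{-s}).$$

The error bound holds for components in the frame (E₀, E₁, X_a) and for all their frame derivatives. Put N = G(ds,·) = E₁ + O(e⁻ˢ). Since E₁ preserves $\hat\gamma^{-1}$, every covector ζ satisfies

$$-\tfrac12(\mathcal L_NG)(\zeta,\zeta)=\zeta(E_0)\big(\zeta(E_0)+\zeta(k)\big)+O(e^{-s})|\zeta|^2.\tag{7}$$

For β ≥ 1 and s ≥ 0 define

$$z=\beta^{-4}e^{3s/4},\qquad \varphi=\beta^5\log(1+z),\qquad\lambda=\varphi'(s).$$

Direct computation gives

$$\tfrac38\beta\le\lambda\le\beta e^{3s/4},\qquad \frac{\lambda'}{\lambda}=\frac{3}{4(1+z)},\qquad|\lambda''|\le\lambda .$$

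In particular,

$$\lambda'/\lambda\ge\tfrac23\ \text{ where }z\le\tfrac18,\qquad\quad \lambda e^{-s}\le2\beta^{-1/3}\ \text{ where }z\ge\tfrac18.\tag{8}$$

For fixed β, the weight $e^\varphi$ grows only like a power of 1/ρ. So functions vanishing to infinite order on H produce no boundary terms at s = ∞.

**Proposition 6.** *There are s₀, β₀ and C with the following property. Let u be smooth and p-periodic in v, supported in s > s₀, vanishing to infinite order on H, and of zero mean in v. Then for β ≥ β₀,*

$$\int\lambda e^{2\varphi}\big(|Du|^2+\lambda^2u^2\big)\le C\int e^{2\varphi}\big(|\Box u|^2+\lambda|Tu|^2\big).\tag{9}$$

*Proof.* Let Pu = div(G du). It differs from Γ□u by O(|Du|), which can be absorbed for large β. So it suffices to prove (9) with P in place of □.

Put $w=e^\varphi u$ and

$$\mathcal E=\int\lambda\big(|Dw|^2+\lambda^2w^2\big).$$

We write o(1) for quantities that are arbitrarily small when s₀ and β are both large.

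With V = λN and n = G(ds,ds), we have $e^\varphi Pu=P_+w+P_-w$, where

$$P_+=P+\lambda^2n,\qquad P_-=-2V-\operatorname{div}V .$$

Integration by parts gives

$$I_1:=2\langle P_+w,P_-w\rangle=\int\Big[-2(\mathcal L_VG)(dw,dw)+2V(\lambda^2n)\,w^2+2w\,G(dw,d\operatorname{div}V)\Big].$$

The last integrand is O(λ|w||Dw|), so it contributes o(1)ℰ. Also $\mathcal L_VG=\lambda\mathcal L_NG-2\lambda'N\otimes N$.

Abbreviate $a=E_0w$, $b=E_1w$ and $q=|d_Sw|_{\hat\gamma}$. By (7),

$$I_1=\int\Big[4\lambda'(b^2+\lambda^2w^2)+4\lambda\,a(a+kw)\Big]+o(1)\mathcal E .$$

A second integration by parts gives

$$I_2:=\langle P_+w,\lambda w\rangle=\int\lambda\big(\lambda^2w^2+a^2-b^2-q^2\big)+o(1)\mathcal E .$$

Therefore

$$I_1-2I_2=\int\lambda\Big[2a^2+4a\,kw+2q^2+\Big(\frac{4\lambda'}{\lambda}+2\Big)b^2+\Big(\frac{4\lambda'}{\lambda}-2\Big)\lambda^2w^2\Big]+o(1)\mathcal E .$$

We now use stationarity. Since Yw = Tw − ∂ᵥw and |∂ᵥw| ≤ Ce⁻ˢ|Dw|, inequality (6) yields

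$$2a^2+4a\,kw+2q^2\ge(1-\theta)(a^2+q^2)-C|Tw|^2-Ce^{-s}|Dw|^2 .$$

By (8), the coefficient 4λ′/λ − 2 is at least 2/3 where z ≤ 1/8. Elsewhere it is at least −2, and there we use the zero mean. The Poincaré inequality on each v-circle gives

$$\int_0^pw^2\,dv\le C\int_0^p(\partial_vw)^2\,dv\le Ce^{-2s}\int_0^p|Dw|^2\,dv .$$

Together with the second part of (8), this shows

$$\int_{z\ge1/8}\lambda^3w^2\le C\beta^{-2/3}\,\mathcal E=o(1)\mathcal E .$$

So for some c₀ > 0 and all sufficiently large s₀ and β,

$$c_0\,\mathcal E\le I_1-2I_2+C\int\lambda|Tw|^2 .$$

On the other hand,

$$I_1-2I_2\le I_1+\|P_+w\|^2+\|\lambda w\|^2\le\|e^\varphi Pu\|^2+o(1)\mathcal E .$$

Finally $Tw=e^\varphi Tu$, and ℰ is comparable to the left side of (9). ∎

**Proof of Theorem 2 when A < 0.** Suppose f is supported in s > s₀ and vanishes to infinite order on H. Then $\int\lambda e^{2\varphi}f^2=-\int e^{2\varphi}f\,\partial_sf$, and Cauchy–Schwarz gives

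$$\int\lambda e^{2\varphi}f^2\le\int\lambda^{-1}e^{2\varphi}(\partial_sf)^2.\tag{10}$$

Let χ(s) vanish near s₀ and equal 1 for s ≥ s₁ = s₀ + 1. Apply (9) to the components of χu, which still have zero mean. Apply (10) to the components of χy. Using (5) and the monotonicity of φ, we get

$$\int_{s\ge s_1}\lambda e^{2\varphi}\big(|Du|^2+\lambda^2|u|^2+|y|^2\big)\le C\int_{s\ge s_1}e^{2\varphi}\big(|Du|^2+\lambda|u|^2+|y|^2\big)+Ce^{2\varphi(s_1)}+C\int_{s\le s_1}\lambda e^{2\varphi}|\chi u|^2 .$$

The last integral may be omitted: it is absorbed by the term $\int_{s\le s_1}\lambda^3e^{2\varphi}|\chi u|^2$, which (9) also provides on the left. The constant C is independent of β.

Since λ ≥ 3β/8, the first integral on the right is absorbed as well when β is large. Dividing by $e^{2\varphi(s_1)}$ gives

$$\beta\int_{s\ge s_1}|y|^2\le C .$$

Letting β → ∞ shows that y = 0 for s ≥ s₁. So K = ∂ᵥ is Killing there. It commutes with T, and Z = T − K = Y is periodic. ∎

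## 5. Continuation through the ergoregion

We now assume the hypotheses of Theorem 3. Objects invariant under T are regarded as objects on Q. Put X = g(T,T).

As in [R1], we use circularity to compare the two null directions tangent to an invariant hypersurface. Our continuity argument runs in the space of null geodesics, and so needs no regularity theory for the boundary of a maximal symmetric region.

### 5.1 Local extension

**Lemma 7.** *Let F be a smooth function near x ∈ Q, with F(x) = 0 and dF(x) spacelike. Suppose that ∇²F(ξ,ξ) < 0 for every null ξ ≠ 0 at x with dF(ξ) = g(T,ξ) = 0. Then any Killing field on {F < 0} that commutes with T extends to such a field near x.*

*Proof.* For Λ = 0 this is [IK, Theorem 2.4]. The following argument covers every Λ.

Take a T-invariant unit spacelike geodesic field b₁ near x with b₁F > 0. Choose a T-invariant orthonormal frame containing b₁ on {F = −ε}, and parallel transport it along b₁.

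Move this hypersurface and its frame by the flow of the given Killing field, and repeat the construction. This gives a one-parameter family of geodesic coordinate systems with parallel frames. Let $b_\mu$ be the coordinate fields and δ the derivative in the parameter at 0. The resulting u and y are T-invariant, satisfy (4), and vanish on {F < 0}.

On Q, the operator □ has real principal symbol. The surface {F = 0} is noncharacteristic, so our hypothesis is exactly strong pseudoconvexity. By [Hö, §§28.2–28.3] there is a weight ψ near x with the following properties: ψ(x) = 0, ψ < 0 on {F ≥ 0}∖{x}, dψ(x) is a negative multiple of dF(x), and

$$\tau^3\|e^{\tau\psi}f\|^2+\tau\|e^{\tau\psi}\partial f\|^2\le C\|e^{\tau\psi}\Box f\|^2$$

for large τ and f supported near x. Since b₁ψ ≠ 0, we also have $\tau\|e^{\tau\psi}f\|\le C\|e^{\tau\psi}b_1f\|$.

Apply these estimates to cutoffs of u and y, and absorb the right side of (4). The cutoff errors are supported where ψ ≤ −c < 0. Letting τ → ∞ gives y = 0 near x. So the variation field of the coordinate systems is Killing, and it is the required extension. ∎

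Let Ω ⊂ Q be the open set of points near which there is a timelike Killing field. It contains {X < 0}. Over Ω the metric is analytic, since in adapted harmonic coordinates it solves an analytic elliptic system [MzH].

By Nomizu's theorem [No], Killing germs continue along paths in Ω, and the continuation is homotopy invariant. **It suffices to prove Ω = Q.**

### 5.2 The collar

Recall that k = cY. For small ρ > 0 the following hold.

**(a) Some combination of T and Z is timelike at each point.** Indeed K − cρZ has squared norm ρ²(−Γ + O(ρ)). In particular the collar lies in Ω.

**(b) We have ∇²ρ(ξ,ξ) < 0 for null ξ ≠ 0 with dρ(ξ) = g(T,ξ) = 0.** To see this, put ζ = ξ♭. Then ζ(k) = −cζ(∂ᵥ) and ζ(E₁) are both O(ρ)|ζ|. Since ζ is null, |ζ(E₀)| is comparable to |ζ|. Along the Hamiltonian flow of G/2, formula (7) gives $\ddot s=-\frac12(\mathcal L_NG)(\zeta,\zeta)>0$.

**(c) Circularity holds:** T♭∧Z♭∧dT♭ = T♭∧Z♭∧dZ♭ = 0. The duals of these forms are constant for commuting Killing fields of an Einstein metric (see [CCH]), and Z has zeros.

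Both (c) and [T,Z] = 0 persist under continuation of the germ of Z.

Fix a small ε > 0 and put D = Q∖{ρ < ε}. The set D ∩ {X ≥ 0} is compact.

### 5.3 The space of rays

At a point of Q with X = 0, the vector ∇X = −2∇_T T is orthogonal to T. It is not a multiple of T, since otherwise that orbit of T would violate (NT). So ∇X is spacelike and nonzero there.

Let 𝒞 be the set of pairs (x,[ξ]) with x ∈ Q and ξ future null and orthogonal to T. Over {X > 0} it is a circle bundle.

Near a point with X = 0, choose an orthonormal frame in which T = ±(t₀,0,0,t₃) with t₀, t₃ > 0, and write ξ = (1,ξ¹,ξ²,ξ³). Orthogonality becomes |η|² = X, where η = t₃(ξ¹,ξ²). So 𝒞 is a smooth four-manifold. In coordinates (X,y) on Q, with y ∈ ℝ², its projection is

$$(\eta,y)\longmapsto(X,y)=(|\eta|^2,y).\tag{11}$$

Normalize ξ by a T-invariant Riemannian metric. The geodesic flow then defines a vector field Ξ on 𝒞. Every orbit leaves the compact set 𝒞|_D in both directions, since otherwise its limit set would contain an orbit violating (NT).

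By (b), a maximal orbit segment in 𝒞|_D is either a single point of tangency with ∂D, or a segment meeting ∂D only at its ends, transversally. We call the latter segments *rays*. They form a three-manifold 𝒢, parametrized by their entrance directions.

Every component of 𝒢 contains arbitrarily short rays. Indeed, at a fixed entrance point the entering directions form an arc whose endpoints are tangent to ∂D. By (b), rays near those endpoints are short.

The flow of Z acts on entrance directions, and hence on 𝒢. We write this circle action as ℓ ↦ ℓ_t. It is free, because by (a) entrance points are not zeros of Z.

Let U ⊂ 𝒢 consist of the rays ℓ such that, for every t,

- the projection of ℓ_t lies in Ω, and
- continuing Z along ℓ_t from the entrance gives Z again at the exit.

The set U is open and invariant, and contains all sufficiently short rays. Every interior point of D with X ≥ 0 lies on a ray. So **it suffices to prove U = 𝒢.**

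Suppose not. Then U/S¹ has a boundary point in the surface 𝒢/S¹. Choose a coordinate disc in U/S¹ whose boundary touches the complement. This gives a ray ℓ ∉ U and a smooth invariant function f near its orbit with

$$f(\ell)=0,\qquad df\ne0,\qquad\{f<0\}\subset U.$$

We regard f as a function on 𝒞 that is constant along rays, so Ξf = 0.

We will show that ℓ projects into Ω. The same argument applies to every ℓ_t. Homotopy invariance of continuation then gives ℓ ∈ U, a contradiction.

### 5.4 The plane spanned by T and Z stays timelike

The one-jet (Z,∇Z) of a Killing field satisfies a linear ODE along any curve. Solve this ODE along each ray, starting at the entrance. We obtain a one-jet depending smoothly on the point of 𝒞.

On {f < 0} it is the jet of the continued Killing field. So the identities satisfied by that field, including (c), hold for the jet on {f ≤ 0} by continuity.

The jet determines the natural lift $\hat Z$ of Z to null directions. On {f < 0}, and hence on {f ≤ 0}, the field $\hat Z$ has three properties:

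- it is tangent to 𝒞;
- it projects to the generator of the circle action on 𝒢;
- it is tangent to 𝒞|_{∂D} at both ends of each ray.

Hence $\hat Zf=0$ there, and $\hat Z$ has a complete flow on the compact cylinder $\bigcup_t\ell_t$.

For an affine tangent ξ of ℓ, the product g(Z,ξ) is constant. It is nonzero by (a). Since g(T,ξ) = 0, the fields T and Z span a plane Π at each point of ℓ.

**Claim.** *Π is timelike along ℓ.*

It is timelike at the entrance. It is also timelike wherever X = 0, since there ξ is parallel to T and so g(T,Z) ≠ 0.

Suppose Π degenerates at a point with X > 0. Then some W = Z + c₁T is null and orthogonal to Π. This remains true, with the same c₁, along the $\hat Z$-orbit of that point, because the inner products of T and Z are constant on the orbit.

Contracting W♭∧T♭∧dW♭ = 0 with W shows that ∇_W W ∈ Π. Also

$$g(\nabla_WW,T)=-g(\nabla_TW,W)=-g(\nabla_WT,W)=0 .$$

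So ∇_W W is parallel to W. The orbit therefore lifts to a null pregeodesic in M tangent to W. It is orthogonal to T and projects into D ∩ {X ≥ 0}. It has infinite Riemannian length in both directions, so it is inextendible. This contradicts (NT) and proves the claim.

### 5.5 The ray ℓ lies over Ω

Suppose instead that x is the first point of ℓ outside Ω. Let $\hat x=(x,[\xi])$ be the corresponding point of 𝒞. Write x(τ) for the projected ray, parametrized by the flow of Ξ with x(0) = x.

**Case 1: X(x) > 0.** Let ϑ be a fibre coordinate on 𝒞 that vanishes along ℓ. If $\partial_\vartheta f(\hat x)\ne0$, then x lies on a ray with f < 0, and so x ∈ Ω. Hence $\partial_\vartheta f(\hat x)=0$.

So $df(\hat x)$ is the pullback of a covector ν ≠ 0 at x, with ν(T) = ν(Z) = ν(ξ) = 0. The vectors T, Z, ξ, ∂_ϑξ form a basis, so ν(∂_ϑξ) ≠ 0. Differentiating Ξf = 0 in ϑ gives

$$f(x(\tau),\vartheta)=a\tau\vartheta+b\vartheta^2+O(|\tau|^3+|\vartheta|^3),\qquad a=-\nu(\partial_\vartheta\xi)\ne0 .$$

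Choose m with am + bm² < 0. Choose a local section σ of 𝒞 → Q through $\hat x$ with

$$d\sigma(\xi)=\Xi+m\,\partial_\vartheta,\qquad d\sigma(Z)=\hat Z\qquad\text{at }x .$$

Put F = f∘σ. Then dF(x) = ν, which is spacelike because it annihilates Π. Also ∇²F(ξ,ξ) = 2(am + bm²) < 0.

Evaluating the transported field along σ gives a smooth vector field near x, again written Z. By homotopy invariance it is Killing on {F < 0}.

On {F ≤ 0} we have $ZF=df(d\sigma(Z)-\hat Z)$. The vector $d\sigma(Z)-\hat Z$ is vertical and vanishes at x, and ∂_ϑf vanishes at $\hat x$. So d(ZF)(x) = 0. Of course TF = 0.

Write ξ = ξ₁ + ξ₂ with ξ₁ ∈ Π and ξ₂ ∈ Π^⊥. The two null lines in ker ν ∩ T^⊥ are spanned by ξ₁ ± ξ₂. For W = T and W = Z,

$$\nabla^2F(W,\xi_2)=-\nu(\nabla_{\xi_2}W)=-\tfrac12\,dW^\flat(\xi_2,\nu^\sharp)=0,$$

because (c) says that dW♭ vanishes on Π^⊥. Hence ∇²F(ξ₁,ξ₂) = 0, and ∇²F is negative on both null lines.

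Lemma 7 now extends Z across x. Since Π is timelike, x ∈ Ω. This is a contradiction.

**Case 2: X(x) = 0.** Use the coordinates (11), centred at x, with dy(∇X) = 0 at x. Every T-invariant function F satisfies

$$\nabla^2F(T,T)=\tfrac12\,dF(\nabla X).\tag{12}$$

Since ξ is parallel to T, it follows that X(x(τ)) is comparable to τ² and that y(x(τ)) = O(τ³). So $\Xi(\hat x)$ is a nonzero vector η₀ in the η-plane.

We claim that near x the set Ω contains {F < 0}, for a function of the form

$$F=\nu(y)-c_2X+C|y|^2,\qquad c_2>0,\quad\nu\text{ linear}.$$

Points with X < 0 already lie in Ω. For X ≥ 0 it suffices to find η with |η|² = X and f(η,y) < 0.

If $d_\eta f(\hat x)\neq0$, take η in the direction of steepest descent. Then f ≤ −c′√X + C′|y|, and the claim holds with ν = 0.

Otherwise

$$f=\nu(y)+B(\eta,\eta)+O(|y|^2+|y||\eta|+|\eta|^3),$$

where B is a symmetric bilinear form, ν ≠ 0 and ν(Z) = 0. Since f vanishes along ℓ, we have B(η₀,η₀) = 0. Differentiating Ξf = 0 in ηᵢ gives

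$$2B(\eta_0,\partial_{\eta_i})=-\nu(\partial_{\eta_i}\xi).$$

The vectors $T,\ Z,\ \partial_{\eta_1}\xi,\ \partial_{\eta_2}\xi$ form a basis, so the right side is nonzero for some i. Hence B takes a negative value. Choosing η in a negative direction gives f ≤ ν(y) − c₂X + C|y|², which proves the claim.

By (12), ∇²F(T,T) = −½c₂|∇X|² < 0 at x. The only null line orthogonal to T there is ℝT. The covector dF is spacelike, since it annihilates T but not ∇X. So F satisfies the hypotheses of Lemma 7.

For small τ < 0, the point x(τ) lies in {F < 0}, which near x is a half-ball contained in Ω. The germ of Z continued along ℓ extends over this half-ball, and then across x by Lemma 7.

At x the field T is null and g(T,Z) ≠ 0, so some combination of T and Z is timelike. Thus x ∈ Ω, again a contradiction.

We conclude that U = 𝒢 and Ω = Q. So g is analytic on M∖H. If M is simply connected, Nomizu's theorem extends K from the collar to M. This proves Theorem 3. ∎

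### 5.6 Proof of Corollary 4

Let M be the union of the domain of outer communications and the future horizon. The structure, regularity and topology theorems for I⁺-regular spacetimes [CC] give (H1), (H2), S ≅ S² and simple connectedness. They also show that M/T is the union of a compact set and the asymptotically flat end, where T is timelike. So Theorem 3 gives a Killing field Z on M that commutes with T.

Killing fields grow at most linearly in an asymptotically flat end [BC]. Hence the projection of Z to M/T is complete, and so is Z. Its time-p map is an isometry that equals the identity near H, and therefore everywhere. Since Z has zeros, the exterior is axisymmetric.

A stationary, axisymmetric, I⁺-regular vacuum exterior with connected horizon is a Kerr exterior, and this theorem does not require analyticity ([CCH, §3]; the degenerate case is [CN]). Since the horizon is degenerate, the Kerr metric is extremal. ∎

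## References

- [AIK] S. Alexakis, A. Ionescu, S. Klainerman, *Hawking's local rigidity theorem without analyticity*, Geom. Funct. Anal. 20 (2010).
- [AS] S. Alexakis, V. Schlue, *Non-existence of time-periodic vacuum spacetimes*, J. Differential Geom. 108 (2018).
- [BC] R. Beig, P. Chruściel, *Killing vectors in asymptotically flat space-times I*, J. Math. Phys. 37 (1996).
- [Bi] O. Biquard, *Continuation unique à partir de l'infini conforme pour les métriques d'Einstein*, Math. Res. Lett. 15 (2008).
- [CC] P. Chruściel, J. L. Costa, *On uniqueness of stationary vacuum black holes*, Astérisque 321 (2008).
- [CCH] P. Chruściel, J. L. Costa, M. Heusler, *Stationary black holes: uniqueness and beyond*, Living Rev. Relativ. 15 (2012).
- [CD] P. Chruściel, E. Delay, *Unique continuation and extensions of Killing vectors at boundaries for stationary vacuum space-times*, J. Geom. Phys. 61 (2011).
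- [CN] P. Chruściel, L. Nguyen, *A uniqueness theorem for degenerate Kerr–Newman black holes*, Ann. Henri Poincaré 11 (2010).
- [Co] A. Colling, *Symmetries of extremal horizons*, arXiv:2512.10200.
- [DL] M. Dunajski, J. Lucietti, *Intrinsic rigidity of extremal horizons*, J. Differential Geom., arXiv:2306.17512.
- [FRW] H. Friedrich, I. Rácz, R. Wald, *On the rigidity theorem for spacetimes with a stationary event horizon or a compact Cauchy horizon*, Comm. Math. Phys. 204 (1999).
- [Ha] S. Hawking, *Black holes in general relativity*, Comm. Math. Phys. 25 (1972).
- [HI] S. Hollands, A. Ishibashi, *On the 'stationary implies axisymmetric' theorem for extremal black holes in higher dimensions*, Comm. Math. Phys. 291 (2009).
- [HLLZ] Y. Huang, J. Li, J. Li, X.-P. Zhu, *The uniqueness of smooth stationary black holes*, arXiv:2611.16853.
- [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators III, IV*, Springer, 1985.
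- [IK] A. Ionescu, S. Klainerman, *Rigidity results in general relativity: a review*, arXiv:1501.01587.
- [MI] V. Moncrief, J. Isenberg, *Symmetries of cosmological Cauchy horizons*, Comm. Math. Phys. 89 (1983).
- [MzH] H. Müller zum Hagen, *On the analyticity of stationary vacuum solutions of Einstein's equation*, Proc. Cambridge Philos. Soc. 68 (1970).
- [No] K. Nomizu, *On local and global existence of Killing vector fields*, Ann. of Math. 72 (1960).
- [Pe] O. Petersen, *Extension of Killing vector fields beyond compact Cauchy horizons*, Adv. Math. 391 (2021).
- [R1] A. Radu, *On rigidity of stationary black holes under a nontrapping assumption*, arXiv:2609.23872.
- [R2] A. Radu, *Rigidity of stationary black holes with small ADM angular momentum*, arXiv:2610.09729.
- [Rá] I. Rácz, *On further generalization of the rigidity theorem for spacetimes with a stationary event horizon or a compact Cauchy horizon*, Class. Quantum Grav. 17 (2000).
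- [Zh] Y. Zhou, *Finite determination of Einstein metrics near degenerate Killing horizons*, arXiv:2611.11495.
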